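\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\el}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{Normalized semidefinite factorizations and their consequences\\ for the planted clique problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random graph on $n$ vertices has only cliques of logarithmic size, but no efficient method is known to certify that it has no clique of size $k=n^{1/2-\varepsilon}$. Lower bounds for this task have been proved for particular hierarchies of semidefinite programs. We prove one for every semidefinite relaxation in which the graph enters through the objective function. If the relaxation has size at most $n^{c\varepsilon^2\log n}$, then on almost every graph it reports a $k$-vertex subgraph of density $1-n^{-\Omega(\log n)}$, while the true maximum is $1/2+o(1)$. The exponent is optimal up to a constant depending on $\varepsilon$. The bound comes from a general theorem which turns an estimate on low-degree polynomials into a lower bound for all semidefinite relaxations. For random tensors, this theorem gives the trade-off between size and quality up to logarithmic factors. The proof normalizes a factorization by an automorphism of the cone, and then writes one of the factors as a sum of squares with bounded coefficients.
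\end{abstract}

\section{Introduction}

Let $\Sym^D_+$ be the cone of real positive semidefinite matrices of order $D$. A \emph{semidefinite relaxation of size $D$} of a finite set $\mathcal V\subseteq\R^m$ is a set
\[
\mathcal Q=\{\varphi(Y)\,:\,Y\in\Sym^D_+\cap\mathcal H\}\supseteq\mathcal V\,,
\]
where $\mathcal H$ is an affine subspace and $\varphi$ is an affine map. Its \emph{value} on an objective $x\in\R^m$ is
\[
\val_{\mathcal Q}(x):=\sup\{\ip{x}{y}\,:\,y\in\mathcal Q\}\,.
\]
No assumption is made on the symmetry of $\mathcal Q$, on its coefficients, or on the time needed to construct it. Linear programs with $D$ inequalities are a special case.

Sizes of relaxations are governed by factorizations of slack matrices~\cite{yannakakis,GPT}. Through this correspondence, Lee, Raghavendra and Steurer~\cite{LRS} obtained the first superpolynomial lower bounds for general semidefinite relaxations of explicit problems. Exponential bounds have recently appeared for perfect matchings~\cite{OpenAI} and for constraint satisfaction problems~\cite{KL}. In such results, one objective on which the relaxation fails is enough. A relaxation may be poor in this sense and still be good on almost every objective.

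The best known problem about typical objectives is \emph{planted clique}~\cite{jerrum,kucera}. The random graph $G(n,1/2)$ has clique number about $2\log_2 n$. Eigenvalues certify a bound of order $\sqrt n$, and they find planted cliques of that order~\cite{AKS}. It is widely believed that no polynomial-time algorithm reaches $n^{1/2-\varepsilon}$. Feige and Krauthgamer~\cite{FK} confirmed this for the Lov\'asz--Schrijver hierarchy. After partial results such as~\cite{MPW}, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin~\cite{BHKKMP} confirmed it for the sum-of-squares hierarchy up to degree $o(\log n)$; see also Pang~\cite{pang}.

These theorems leave open whether some other small semidefinite program does better. The comparison between sums of squares and general relaxations in~\cite{LRS} does not answer this question, because it hides a hard instance in a small subset of the variables, and the result is far from a random graph. The average-case bounds of Braun, Fiorini and Pokutta~\cite{BFP} concern linear programs in a different model. To our knowledge, no superpolynomial lower bound was known for general semidefinite relaxations on $G(n,1/2)$.

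We prove such a bound, with the right order of magnitude in the exponent. Let $\mathcal V$ consist of the edge incidence vectors of all $k$-cliques of the complete graph, and let the objective count the edges of $G$. For $k=\lfloor n^{1/2-\varepsilon}\rfloor$, we show that every relaxation of size at most
\[
N=n^{\varepsilon^2(\log_2 n)/4000}
\]
has value greater than $\binom k2-1/N$ on all but a vanishing fraction of the graphs. A linear program of size $n^{O(\log n)}$ brings the value close to $\frac12\binom k2$. We also treat random tensors of order $p\geq3$. There, sum-of-squares certificates were known~\cite{RRS,BGL}, as were lower bounds for that hierarchy~\cite{BGL,HKPRSS,PR}. We show that no semidefinite relaxation improves on those certificates by more than logarithmic factors.

Our starting point is the work of Brown, Pashkovich and Tun\c{c}el~\cite{BPT} on normalization, which extends a theorem of Bri\"et, Dadush and Pokutta~\cite{BDP}. They apply an automorphism of the cone to a factorization, so that the Euclidean norms of both factors are bounded in terms of the factorized entries. In~\cite{BPT} this prepares a counting argument. We use it to regard one factor as a function of the random objective with small mean square. This is the only way in which the size of the relaxation enters our proof.

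Several other ideas are borrowed. Our test function is the truncated likelihood ratio used for \emph{pseudo-calibration} in~\cite{BHKKMP}. It has been conjectured that pseudo-calibration succeeds whenever low-degree polynomials fail; see~\cite{HKPRSS,RSS}. Theorem~\ref{thm:positivity} is an approximate statement of this kind for the models considered here. Measuring low-degree polynomials by the overlap of two independent solutions is standard~\cite{KWB}. Truncating a square root in order to keep positivity is an idea of~\cite{LRS}. The passage from one coordinate to many follows the pattern of hypercontractive inequalities~\cite{bonami,BRW}. The step that we add is Theorem~\ref{thm:sos}.

One limitation should be kept in mind. The programs in~\cite{BHKKMP,pang} impose the non-edges of $G$ as exact constraints. Our points have total weight below $1/N$ on the non-edges, but we do not prove that this weight is zero. Hence our theorem covers all relaxations in the sense above, but does not formally contain those two results.

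\subsection{Problem of Certifying Random Objectives}\label{sec:problem}

Let $x$ be uniformly distributed on $\{-1,1\}^m$. Given $\mathcal V$, we ask how large a relaxation must be if $\val_{\mathcal Q}(x)$ is to be small with noticeable probability.

We fix a number $\eta\in(0,1]$ and an integer $\ell\geq1$, and we work in one of two settings.
\begin{enumerate}
\item[(A)] $\mathcal V\subseteq\{0,1\}^m$, and every vector in $\mathcal V$ has exactly $w\geq1$ ones. We put $\Omega:=\{0,\eta\}$.
\item[(B)] $\mathcal V\subseteq\{-1,1\}^m$ and $100\eta^4m\leq1$. We put $w:=m$ and $\Omega:=\{-\eta,\eta\}$.
\end{enumerate}
Let $v$ and $v'$ be drawn from an arbitrary fixed distribution on $\mathcal V$, independently of each other and of $x$. Write $\el_j$ for the elementary symmetric polynomial of degree $j$, and $\circ$ for the entrywise product. Define
\begin{equation}\label{eq:Lambda}
L_j(v,x):=\eta^j\el_j(x\circ v)\,,\qquad \Lambda(v,x):=\sum_{j=0}^{\ell}L_j(v,x)\,,
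\end{equation}
and
\begin{equation}\label{eq:Gamma}
\omega_j:=\eta^{2j}\,\E\,|\el_j(v\circ v')|\,,\qquad \Gamma:=\sum_{j=1}^{\ell+1}140^j\,\omega_j\,.
\end{equation}
The function $\Lambda$ is the part of degree at most $\ell$ of $\prod_i(1+\eta v_ix_i)$. This product is the density of the \emph{planted} distribution, under which $x$ has mean $\eta v$. When $\Gamma$ is small, polynomials of degree $\ell$ cannot tell the planted distribution from the uniform one.

For a vector $u$ and a set $I\subseteq[m]:=\{1,\ldots,m\}$, we write $u_I:=\prod_{i\in I}u_i$. Matrices carry the Frobenius inner product and norm. We have not optimized any constants.

In Section~\ref{sec:normalization}, we pass from a relaxation to a normalized factorization. In Section~\ref{sec:sos}, we construct sums of squares with bounded coefficients, and deduce that $\Lambda$ is almost nonnegative against every normalized factorization. In Section~\ref{sec:random}, we derive the general lower bound and apply it to cliques and to tensors.

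\section{Normalization and Relaxations}\label{sec:normalization}

In this section, we show that the objectives on which a small relaxation succeeds admit a factorization with small norms. We begin with the normalization result in the form that we need.

\begin{lemma}\label{lem:normalization}
Let $\mathcal A,\mathcal B\subseteq\Sym^D_+$ be finite sets, and let $\Delta>0$ satisfy $\ip{A}{B}\leq\Delta$ for all $A\in\mathcal A$, $B\in\mathcal B$. Then there is a self-adjoint automorphism $T$ of $\Sym^D_+$ such that
\[
\norm{TA}^2\leq D\Delta\qquad\text{and}\qquad\norm{T^{-1}B}^2\leq D\Delta\qquad\text{for all}\quad A\in\mathcal A,\ B\in\mathcal B\,.
\]
\end{lemma}

\begin{proof}
Theorem~6 of~\cite{BPT} gives this conclusion for every symmetric cone, with its Carath\'eodory number in place of $D$, provided that the conic hulls of both sets meet the interior of the cone. The Carath\'eodory number of $\Sym^D_+$ is $D$. To meet the proviso, add a small positive multiple of the identity to both sets. If the multiple is small enough, all inner products remain at most $\Delta$.
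\end{proof}

Note that $\ip{TA}{T^{-1}B}=\ip{A}{B}$. The next lemma combines this with the usual factorization argument~\cite{GPT,LRS}.

\begin{lemma}\label{lem:factorization}
In setting \textup{(A)} or \textup{(B)}, let $\mathcal Q$ be a semidefinite relaxation of $\mathcal V$ of size $D$, let $\beta\leq w$, and put
\[
\mathcal G:=\{x\in\{-1,1\}^m\,:\,\val_{\mathcal Q}(x)\leq\beta\}\,.
\]
There are matrices $A_v,B_x\in\Sym^{D+1}_+$, for $v\in\mathcal V$ and $x\in\{-1,1\}^m$, such that
\begin{enumerate}[(i)]
\item $\ip{A_v}{B_x}=\beta-\ip{x}{v}$ for all $v\in\mathcal V$ and $x\in\mathcal G$;
\item $B_x=0$ for all $x\notin\mathcal G$;
\item $\norm{A_v}^2\leq2w(D+1)$ and $\norm{B_x}^2\leq2w(D+1)$ for all $v$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $v$, choose $Y_v\in\Sym^D_+\cap\mathcal H$ with $\varphi(Y_v)=v$, and let $\overline Y$ be the average of these matrices. Let $\mathcal H'$ consist of the matrices in $\mathcal H$ whose range lies in the range of $\overline Y$. Every $Y_v$ belongs to $\mathcal H'$.

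Fix $x\in\mathcal G$ and maximize $\ip{x}{\varphi(Y)}$ over $\Sym^D_+\cap\mathcal H'$. Viewed as a program over matrices on the range of $\overline Y$, this problem has the Slater point $\overline Y$. Its value $\beta_x$ is at most $\beta$. By strong duality there is $C_x\in\Sym^D_+$ with
\[
\beta_x-\ip{x}{\varphi(Y)}=\ip{C_x}{Y}\qquad\text{for all}\quad Y\in\mathcal H'\,.
\]
The block diagonal matrices $A_v:=Y_v\oplus1$ and $B_x:=C_x\oplus(\beta-\beta_x)$ satisfy (i). Define the remaining $B_x$ by (ii). All inner products are at most $2w$, since $|\ip{x}{v}|\leq w$. Now Lemma~\ref{lem:normalization} gives (iii) and preserves (i) and (ii).
\end{proof}

Nothing is known about the way in which $B_x$ depends on $x$. The next section shows that positive semidefiniteness and the norm bound are all that is needed.

\section{Sums of Squares with Bounded Coefficients}\label{sec:sos}

Let $x\mapsto B_x$ be a function from $\{-1,1\}^m$ to $\Sym^D_+$. Its multilinear extension
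\[
\widetilde B(u):=\E_x\Big[B_x\prod_{i=1}^m(1+u_ix_i)\Big]
\]
is positive semidefinite for $u\in[-1,1]^m$, but the low-degree part of $\widetilde B$ need not be. In contrast, a sum of squares remains one when each squared polynomial is truncated. We therefore look for a representation of $\widetilde B$ as a sum of squares whose coefficients are controlled by $\E\norm{B_x}^2$, with no dependence on $m$ or $D$.

Throughout this section, $\Omega$ is $\{0,\eta\}$ or $\{-\eta,\eta\}$, where $0<\eta\leq1$.

\subsection{One Coordinate}

\begin{lemma}\label{lem:one}
For all $B_+,B_-\in\Sym^D_+$ there is $M\in\Sym^{2D}_+$, with blocks $M_{00},M_{01},M_{10},M_{11}$ of order $D$, such that
\begin{enumerate}[(i)]
\item $\displaystyle\frac{1+u}2B_++\frac{1-u}2B_-=M_{00}+\sqrt5\,u\,(M_{01}+M_{10})+5u^2M_{11}$ for all $u\in\Omega$;
\item $\displaystyle\norm{M}^2\leq\frac12\big(\norm{B_+}^2+\norm{B_-}^2\big)$.
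\end{enumerate}
\end{lemma}

\begin{proof}
Put $a:=\frac12(B_+^{1/2}+B_-^{1/2})$ and $d:=\frac12(B_+^{1/2}-B_-^{1/2})$. These matrices are symmetric, and $a+d$ and $a-d$ are positive semidefinite. We have $B_\pm=a^2+d^2\pm(ad+da)$, and hence
\begin{align}
\frac{1+u}2B_++\frac{1-u}2B_-&=(a+ud)^2+(1-u^2)\,d^2\,,\label{eq:square}\\
\frac12\big(\norm{B_+}^2+\norm{B_-}^2\big)&=\norm{a^2+d^2}^2+\norm{ad+da}^2\,.\label{eq:parallelogram}
\end{align}
There are $\lambda,\mu\in[-1,1]$ with $\sqrt{1-u^2}=\lambda+\mu u$ for both $u\in\Omega$. For $\Omega=\{0,\eta\}$, take $\lambda=1$ and $\mu=(\sqrt{1-\eta^2}-1)/\eta$. For $\Omega=\{-\eta,\eta\}$, take $\lambda=\sqrt{1-\eta^2}$ and $\mu=0$. Define
\[
M:=\begin{pmatrix}a\\ d/\sqrt5\end{pmatrix}\begin{pmatrix}a\\ d/\sqrt5\end{pmatrix}^{\!\top}
+\begin{pmatrix}\lambda d\\ \mu d/\sqrt5\end{pmatrix}\begin{pmatrix}\lambda d\\ \mu d/\sqrt5\end{pmatrix}^{\!\top}.
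\]
Then $M$ is positive semidefinite, and (i) follows from~\eqref{eq:square}. The blocks are
\[
M_{00}=a^2+\lambda^2d^2\,,\qquad M_{01}=M_{10}^\top=\frac{ad+\lambda\mu d^2}{\sqrt5}\,,\qquad M_{11}=\frac{(1+\mu^2)\,d^2}5\,.
\]

Let $\tau:=\norm{ad}$. Since $a$ and $dad$ are positive semidefinite,
\begin{equation}\label{eq:anticommutator}
\norm{ad+da}^2=2\tau^2+2\tr(a\cdot dad)\geq2\tau^2\,.
\end{equation}
Next, let $f_1,\ldots,f_D$ be an orthonormal basis of eigenvectors of $d$, with eigenvalues $\delta_1,\ldots,\delta_D$. From $a\pm d\succeq0$ we get $\norm{af_i}\geq f_i^\top af_i\geq|\delta_i|$. Therefore
\[
\tau^2=\sum_i\delta_i^2\norm{af_i}^2\geq\sum_i\delta_i^4=\norm{d^2}^2\,.
\]
It follows that $\norm{M_{01}}\leq2\tau/\sqrt5$ and $\norm{M_{11}}\leq2\tau/5$. Moreover, $0\preceq M_{00}\preceq a^2+d^2$ gives $\norm{M_{00}}\leq\norm{a^2+d^2}$. Thus
\[
\norm M^2\leq\norm{a^2+d^2}^2+\Big(\frac85+\frac4{25}\Big)\tau^2\leq\norm{a^2+d^2}^2+2\tau^2\,.
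\]
Together with~\eqref{eq:parallelogram} and~\eqref{eq:anticommutator}, this proves (ii).
\end{proof}

\subsection{Many Coordinates}

Lemma~\ref{lem:one} loses nothing in the norm and holds in every dimension, so it can be applied to its own output. A new square root is taken for each coordinate.

\begin{thm}\label{thm:sos}
Let $B_x\in\Sym^D_+$ for $x\in\{-1,1\}^m$. There is a positive semidefinite matrix $M$, with blocks $M_{IJ}$ of order $D$ indexed by $I,J\subseteq[m]$, such that $\norm M^2\leq\E_x\norm{B_x}^2$ and
\begin{equation}\label{eq:sos}
\widetilde B(u)=\sum_{I,J\subseteq[m]}5^{(|I|+|J|)/2}\,u_Iu_J\,M_{IJ}\qquad\text{for all}\quad u\in\Omega^m\,.
\end{equation}
\end{thm}

\begin{proof}
For $r=0,\ldots,m$ we construct a positive semidefinite matrix $M^{(r)}$, depending on $x_{r+1},\ldots,x_m$, with blocks indexed by subsets of $[r]$. It will satisfy $\E\norm{M^{(r)}}^2\leq\E\norm{B_x}^2$ and
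\[
\E_{x_1,\ldots,x_r}\Big[B_x\prod_{i=1}^r(1+u_ix_i)\Big]=\sum_{I,J\subseteq[r]}5^{(|I|+|J|)/2}\,u_Iu_J\,M^{(r)}_{IJ}\qquad\text{for all}\quad u\in\Omega^r\,.
\]
Start with $M^{(0)}:=B_x$. Given $M^{(r)}$, fix $x_{r+2},\ldots,x_m$ and apply Lemma~\ref{lem:one} to the two values of $M^{(r)}$ at $x_{r+1}=\pm1$. Call the result $M^{(r+1)}$. Label the first half of its block rows and columns by the sets $I\subseteq[r]$, and the second half by the sets $I\cup\{r+1\}$.

Multiply the identity for $r$ by $1+u_{r+1}x_{r+1}$, average over $x_{r+1}$, and use part (i) of the lemma in each block. This gives the identity for $r+1$. Part (ii), averaged over $x_{r+2},\ldots,x_m$, gives the norm bound. Finally, take $M:=M^{(m)}$.
\end{proof}

We now return to the notation of Section~\ref{sec:problem}.

\begin{thm}\label{thm:positivity}
In setting \textup{(A)} or \textup{(B)}, suppose that $\Gamma\leq1$. Let $A_v$, $v\in\mathcal V$, and $B_x$, $x\in\{-1,1\}^m$, be positive semidefinite matrices of any common order. Then
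\[
\E_{v,x}\big[\Lambda(v,x)\ip{A_v}{B_x}\big]\geq-\sqrt6\cdot2^{-\ell/2}\cdot\max_v\norm{A_v}\cdot\big(\E_x\norm{B_x}^2\big)^{1/2}\,.
\]
\end{thm}

The plan is to compare two truncations of~\eqref{eq:sos}. One is by the degree of the resulting monomial, and it equals $\E_x[\Lambda(v,x)B_x]$. The other is by the sizes of $I$ and $J$, and it is positive semidefinite. They differ only in terms with $|I\cup J|>\ell/2$. After averaging over $v$, the Cauchy--Schwarz inequality bounds these terms by means of $\norm M$ and $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Let $M$ be given by Theorem~\ref{thm:sos}. For $I,J\subseteq[m]$, let $S(I,J)$ be the union $I\cup J$ in setting (A), and the symmetric difference of $I$ and $J$ in setting (B). In both settings,
\begin{equation}\label{eq:reduction}
u_Iu_J=\eta^{|I|+|J|-|S(I,J)|}\,u_{S(I,J)}\qquad\text{for all}\quad u\in\Omega^m\,.
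\end{equation}
On the other hand, $\widetilde B(u)=\sum_Su_S\,\E_x[x_SB_x]$. The functions $u\mapsto u_S$ are linearly independent on $\Omega^m$, so we may compare the coefficients of each $u_S$ in~\eqref{eq:sos}. From now on let $u:=\eta v\in\Omega^m$. Keeping the sets with $|S|\leq\ell$, we obtain
\begin{equation}\label{eq:truncation}
\E_x[\Lambda(v,x)B_x]=\sum_{I,J\,:\,|S(I,J)|\leq\ell}5^{(|I|+|J|)/2}\,u_Iu_J\,M_{IJ}\,.
\end{equation}

All pairs with $|I|\leq\ell/2$ and $|J|\leq\ell/2$ occur in~\eqref{eq:truncation}. Their total is a positive semidefinite matrix, because $M$ is positive semidefinite. Hence its inner product with $A_v$ is nonnegative. Let $\mathcal E$ be the set of the remaining pairs in~\eqref{eq:truncation}, and put $\alpha_S:=\norm{\E_v[u_SA_v]}^2$. By~\eqref{eq:reduction} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\E_{v,x}\big[\Lambda(v,x)\ip{A_v}{B_x}\big]\geq-\norm M\cdot\Big(\sum_{(I,J)\in\mathcal E}c_{IJ}\,\alpha_{S(I,J)}\Big)^{1/2},
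\end{equation}
where $c_{IJ}:=5^{|I|+|J|}\,\eta^{2(|I|+|J|-|S(I,J)|)}$.

\emph{Claim:} For every $S\subseteq[m]$,
\[
\sum_{I,J\,:\,S(I,J)=S}4^{|I\cup J|}\,c_{IJ}\leq3\cdot140^{|S|}\,.
\]

\emph{Proof of Claim:} The sum is a product over the coordinates. In setting (A), an element of $S$ lies in $I$ only, in $J$ only, or in both. It contributes $4(5+5+25\eta^2)\leq140$, and an element outside $S$ contributes $1$. In setting (B), an element of $S$ lies in exactly one of the two sets and contributes $4(5+5)=40$. An element outside $S$ lies in neither or in both, and contributes $1+100\eta^4$. Finally, $(1+100\eta^4)^m\leq\exp(1)<3$.
\hfill$\Diamond$

Every pair in $\mathcal E$ has $|I\cup J|>\ell/2$, and so $1\leq2^{-\ell}4^{|I\cup J|}$. Furthermore,
\[
\sum_{|S|=j}\alpha_S=\eta^{2j}\,\E_{v,v'}\big[\ip{A_v}{A_{v'}}\,\el_j(v\circ v')\big]\leq\omega_j\max_v\norm{A_v}^2\,.
\]
Since $\omega_0=1$, the claim shows that the sum in~\eqref{eq:CS} is at most
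\[
3\cdot2^{-\ell}\sum_{j=0}^{\ell}140^j\omega_j\cdot\max_v\norm{A_v}^2\leq3\cdot2^{-\ell}(1+\Gamma)\max_v\norm{A_v}^2\leq6\cdot2^{-\ell}\max_v\norm{A_v}^2\,.
\]
The bound $\norm M^2\leq\E_x\norm{B_x}^2$ completes the proof.
\end{proof}

\section{Normalized Factorizations and Random Instances}\label{sec:random}

Theorem~\ref{thm:positivity} says that a normalized factorization cannot have a noticeably negative average against $\Lambda$. However, under $\Lambda$ the objective $\ip{x}{v}$ behaves as it does under the planted distribution, where its mean is $\eta w$. So the slack $\beta-\ip{x}{v}$ has a negative average when $\beta<\eta w$. We first make this conflict quantitative, and then estimate $\Gamma$ in two examples.

\subsection{A General Lower Bound}

\begin{thm}\label{thm:general}
In setting \textup{(A)} or \textup{(B)}, suppose that $\Gamma\leq1$. For every semidefinite relaxation $\mathcal Q$ of $\mathcal V$ of size $D\geq1$, and every $\gamma>0$,
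\[
\Pr_x\big[\val_{\mathcal Q}(x)\leq\eta w-\gamma\big]^{1/2}\leq\Big(1+\frac{1-\eta^2}{\eta\gamma}\Big)\sqrt\Gamma+\frac{11\,Dw}{\eta\gamma}\,2^{-\ell/2}\,.
\]
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:factorization} with $\beta:=\eta w-\gamma$, and let $q:=\Pr[x\in\mathcal G]$. We may assume $q>0$. By parts (ii) and (iii) of the lemma, $\E_x\norm{B_x}^2\leq2w(D+1)q$. As $2\sqrt6\,(D+1)\leq10D$, Theorem~\ref{thm:positivity} gives
\begin{equation}\label{eq:lower}
\E_{v,x}\big[\Lambda(v,x)\ip{A_v}{B_x}\big]\geq-10\,Dw\,2^{-\ell/2}\sqrt q\,.
\end{equation}

We now evaluate the left side using part (i). Put
\[
Z(x):=\E_v\,\Lambda(v,x)\qquad\text{and}\qquad R(x):=\E_v\big[(\eta\ip{x}{v}-\eta^2w)\,\Lambda(v,x)\big]\,.
\]
Then
\begin{equation}\label{eq:evaluation}
\E_{v,x}\big[\Lambda(v,x)\ip{A_v}{B_x}\big]=-\gamma\,\E_x[\mathbf 1_{\mathcal G}Z]-\eta^{-1}\,\E_x[\mathbf 1_{\mathcal G}R]\,.
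\end{equation}
The functions $Z_j(x):=\E_vL_j(v,x)$ are homogeneous multilinear polynomials of distinct degrees, so they are orthogonal. Also $Z_0=1$ and
\[
\E_xZ_j^2=\eta^{2j}\,\E\,\el_j(v\circ v')\leq\omega_j\,.
\]
In particular $\E_x(Z-1)^2\leq\Gamma$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Z}
\E_x[\mathbf 1_{\mathcal G}Z]\geq q-\sqrt{q\,\Gamma}\,.
\end{equation}

The vector $\eta\,x\circ v$ has exactly $w$ nonzero entries, each equal to $\pm\eta$. Hence, with $L_{-1}:=0$,
\[
\eta\ip{x}{v}\,L_j=(j+1)L_{j+1}+\eta^2(w-j+1)L_{j-1}\,.
\]
Sum this over $j=0,\ldots,\ell$, subtract $\eta^2w\Lambda$, and average over $v$. The result is
\[
R=(1-\eta^2)\sum_{j=1}^{\ell-1}jZ_j+(\ell-\eta^2w)Z_\ell+(\ell+1)Z_{\ell+1}\,.
\]
Since $j^2\leq140^j$, the first sum has mean square at most $\Gamma$. The last two coefficients are at most $(\ell+1)w$ in absolute value. We also have $\omega_\ell+\omega_{\ell+1}\leq140^{-\ell}$ and $(\ell+1)140^{-\ell/2}\leq2^{-\ell/2}$. Therefore
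\begin{equation}\label{eq:R}
\big|\E_x[\mathbf 1_{\mathcal G}R]\big|\leq\sqrt q\,\Big((1-\eta^2)\sqrt\Gamma+w\,2^{-\ell/2}\Big)\,.
\end{equation}
Substitute~\eqref{eq:Z} and~\eqref{eq:R} into~\eqref{eq:evaluation}, compare with~\eqref{eq:lower}, and divide by $\gamma\sqrt q$. We get
\[
\sqrt q\leq\sqrt\Gamma+\frac{(1-\eta^2)\sqrt\Gamma+w\,2^{-\ell/2}}{\eta\gamma}+\frac{10\,Dw\,2^{-\ell/2}}{\gamma}\,,
\]
which implies the statement.
\end{proof}

The normalization in~\cite{BPT} depends on the Carath\'eodory number of the cone and not on its dimension. This gives an extension at no extra cost.

\begin{rem}
Theorem~\ref{thm:general} and its consequences hold for relaxations over any product of positive semidefinite cones and second-order cones. Here $D$ is the sum of the orders of the former plus twice the number of the latter, whatever their dimensions.

Indeed, nonzero faces of such a product are products of the same kind, with no larger $D$. So the proofs in Section~\ref{sec:normalization} apply. After normalizing, map each second-order cone into a positive semidefinite cone by $(t,z)\mapsto(tI+\sum_iz_iG_i)/\sqrt h$. Here the $G_i$ are traceless, pairwise anticommuting, symmetric orthogonal matrices of some order $h$. This map preserves inner products, and Theorem~\ref{thm:positivity} does not depend on the order of the matrices.
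\end{rem}

\subsection{Application to Cliques}

Let $\mathcal V_{n,k}\subseteq\{0,1\}^{\binom n2}$ be the set of edge incidence vectors of the $k$-cliques in the complete graph on $[n]$. For a relaxation $\mathcal Q$ of $\mathcal V_{n,k}$ and a graph $G$ on $[n]$, put
\[
\val_{\mathcal Q}(G):=\sup\Big\{\sum_{f\in E(G)}y_f\,:\,y\in\mathcal Q\Big\}\,.
\]
For $\mathcal Q=\conv\mathcal V_{n,k}$, this is the largest number of edges spanned by $k$ vertices of $G$. If $k/\log n\to\infty$, it equals $(\frac12+o(1))\binom k2$ for almost every graph. The next theorem is our main result. The case of cliques is $\eta=1$.

\begin{thm}\label{thm:clique}
Let $s\geq1$, $\eta\in(0,1]$ and $2\leq k\leq2^{-s}\sqrt n$. Put
\[
N:=2^{\,s^2/(4000\eta^2)}\,,
\]
and assume $N\geq n/\eta$. Let $\mathcal Q$ be a semidefinite relaxation of $\mathcal V_{n,k}$ of size at most $N$. Then, with probability at least $1-16\cdot4^{-s}$ over $G\sim G(n,1/2)$,
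\[
\val_{\mathcal Q}(G)>\frac{1+\eta}2\binom k2-\frac{1-\eta^2}\eta-\frac1N\,.
\]
\end{thm}

\begin{proof}
We are in setting (A) with $w=\binom k2$. We may add the equation $\sum_fy_f=w$ to $\mathcal Q$, as this keeps the size and does not increase the value. Let $x_f=1$ for the edges of $G$ and $x_f=-1$ for the other pairs. Then $x$ is uniform, and $\val_{\mathcal Q}(G)=\frac12(w+\val_{\mathcal Q}(x))$.

Give $\mathcal V_{n,k}$ the uniform distribution, and set
\[
\ell:=\Big\lfloor\frac{s^2}{400\eta^2}\Big\rfloor-1\,,\qquad\gamma:=\frac{1-\eta^2}\eta+\frac1N\,.
\]
Then $\ell\geq10\log_2N-2\geq1$, and $2^{-\ell/2}\leq2N^{-5}$.

Two independent random $k$-sets share exactly $t$ vertices with probability at most
\[
\binom kt\Big(\frac kn\Big)^t\leq\Big(\frac{k^2}n\Big)^t\leq4^{-st}\,.
\]
In that case $v\circ v'$ has $\binom t2$ ones, so $0\leq\el_j(v\circ v')\leq(t^2/2)^j/j!$. For $t\leq1$ and $j\geq1$ this polynomial vanishes. For $j\leq\ell+1$ we have $(2j)!/j!\leq(2(\ell+1))^j$. Hence
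\[
\sum_{j=1}^{\ell+1}\frac{(70\eta^2t^2)^j}{j!}\leq\sum_{j\geq1}\frac{\big(140(\ell+1)\eta^2t^2\big)^j}{(2j)!}\leq\exp\big(\eta t\sqrt{140(\ell+1)}\big)\leq\exp(0.6\,st)\leq2^{st}\,.
\]
It follows that
\[
\Gamma\leq\sum_{t\geq2}4^{-st}\,2^{st}\leq2\cdot4^{-s}<1\,.
\]

Now apply Theorem~\ref{thm:general}. By the choice of $\gamma$, its first term is at most $2\sqrt\Gamma\leq2\sqrt2\cdot2^{-s}$. Each of $D$, $w/\eta$ and $1/\gamma$ is at most $N$. So its second term is at most $22N^{-2}\leq22n^{-2}$, which is below $2^{-s}$ because $n\geq4\cdot4^s\geq16$. Thus $\val_{\mathcal Q}(x)>\eta w-\gamma$ with probability at least $1-16\cdot4^{-s}$. For such $x$ we have $\val_{\mathcal Q}(G)>\frac12(1+\eta)w-\frac12\gamma$.
\end{proof}

For fixed $\varepsilon\in(0,1/2)$ and large $n$, the choice $\eta=1$ and $s=\varepsilon\log_2n$ gives the statement in the introduction. The choice $s=\sqrt{4000\,C\log_2n}$, for a constant $C\geq1$, shows that relaxations of size $n^C$ fail for all $k$ up to $\sqrt n\cdot2^{-O(\sqrt{\log n})}$.

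The following example shows that, for $k=\lfloor n^{1/2-\varepsilon}\rfloor$, the exponent in Theorem~\ref{thm:clique} has the right dependence on both $n$ and $\eta$.

\begin{example}
Let $t:=\lceil32\eta^{-2}\ln n\rceil+1$, and suppose that $t\leq k$. Consider
\[
\mathcal Q:=\frac{\binom k2}{\binom t2}\,\conv\mathcal V_{n,t}\,.
\]
This set has a linear description with $\binom nt$ nonnegative variables. It contains $\mathcal V_{n,k}$, as one sees by averaging over the $t$-subsets of a $k$-clique. By Hoeffding's inequality, the probability that some $t$ vertices of $G(n,1/2)$ span a subgraph of density above $\frac12+\frac\eta4$ is at most
\[
n^t\exp\big(-\eta^2t(t-1)/16\big)\leq n^{-t}\,.
\]
So a linear program of size $n^{O(\eta^{-2}\log n)}$ has value at most $(\frac12+\frac\eta4)\binom k2$ on almost every graph.
\end{example}

\subsection{Application to Tensors}

Fix an integer $p\geq3$, let $m:=n^p$, and let $\mathcal T_{n,p}:=\{z^{\otimes p}\,:\,z\in\{-1,1\}^n\}$. An objective $x$ is now a tensor with independent random signs. By Hoeffding's inequality and a union bound, its maximum over $\mathcal T_{n,p}$ is $O(n^{(p+1)/2})$ with high probability.

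\begin{thm}\label{thm:tensor}
For every $p\geq3$ there is $c_p>0$ such that the following holds for all sufficiently large $n$. Let $\ell$ be an integer with $4p\log_2n\leq\ell\leq n$, and let $\mathcal Q$ be a semidefinite relaxation of $\mathcal T_{n,p}$ of size at most $2^{\ell/8}$. Then, with probability $1-O(\ell^{-1/2})$,
\[
\val_{\mathcal Q}(x)\geq c_p\,\frac{n^{3p/4}}{\ell^{(p-2)/4}}\,.
\]
\end{thm}

\begin{proof}
Put $\delta:=(2p)^{-p/2}/1000$ and $\eta^2:=\delta\,n^{-p/2}\ell^{1-p/2}$. Then $100\eta^4m=100\delta^2\ell^{2-p}\leq1$, so we are in setting (B). Let $v=z^{\otimes p}$ and $v'=(z')^{\otimes p}$ for independent uniform $z,z'\in\{-1,1\}^n$.

For $y\in\{-1,1\}^m$, write $\sigma:=|\sum_iy_i|$. For complex $\zeta$ we have
\[
\prod_i|1+\zeta y_i|=\prod_i\big(1+2y_i\operatorname{Re}\zeta+|\zeta|^2\big)^{1/2}\leq\exp\big(|\zeta|\sigma+|\zeta|^2m/2\big)\,.
\]
On the circle $|\zeta|=j/(\sigma+\sqrt{jm})$, the exponent is at most $j$. Cauchy's estimate therefore gives
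\[
|\el_j(y)|\leq\Big(\frac{3(\sigma+\sqrt{jm})}j\Big)^j\qquad\text{for all}\quad j\geq1\,.
\]
For $y=v\circ v'$ we have $\sigma=|\ip{z}{z'}|^p$. Khintchine's inequality gives $(\E\sigma^j)^{1/j}\leq(pjn)^{p/2}$, and clearly $\sqrt{jm}\leq(pjn)^{p/2}$. By Minkowski's inequality,
\[
\omega_j\leq\Big(\frac{6\eta^2(pjn)^{p/2}}j\Big)^j=\Big(3\delta\,(2p)^{p/2}\Big(\frac j{2\ell}\Big)^{p/2-1}\Big)^j\,.
\]
For $1\leq j\leq\ell+1\leq2\ell$, this yields $140^j\omega_j\leq2^{-j}(j/2\ell)^{1/2}$. Hence $\Gamma\leq\sqrt{2/\ell}\leq1$.

Take $\gamma:=\eta m/2$. Since $\ell\leq n$, we have
\[
\eta\gamma=\tfrac12\,\delta\,n^{p/2}\ell^{1-p/2}\geq\tfrac12\,\delta n\geq1
\]
for large $n$. Also $Dw\leq2^{\ell/8}\,2^{\ell/4}$. Theorem~\ref{thm:general} now gives
\[
\Pr\big[\val_{\mathcal Q}(x)\leq\eta m/2\big]^{1/2}\leq2(2/\ell)^{1/4}+11\cdot2^{-\ell/8}\,.
\]
Finally, $\eta m/2=\frac12\sqrt\delta\,n^{3p/4}\ell^{-(p-2)/4}$.
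\end{proof}

Sum-of-squares relaxations of size $n^{O(\ell)}$ attain the value in Theorem~\ref{thm:tensor} up to a factor polylogarithmic in $n$~\cite{RRS,BGL}. So, on random tensors, they are optimal among all semidefinite relaxations up to such factors. In particular, a relaxation of polynomial size has value at least $n^{3p/4}$ up to a power of $\log n$. A relaxation whose value is $O(n^{(p+1)/2})$ on a constant fraction of the tensors must have size $2^{\Omega(n)}$.

\begin{thebibliography}{99}

\bibitem{AKS} N. Alon, M. Krivelevich, B. Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms} 13 (1998).

\bibitem{BHKKMP} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.} 48 (2019).

\bibitem{BRW} A. Ben-Aroya, O. Regev, R. de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. FOCS 2008.

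\bibitem{BGL} V. Bhattiprolu, V. Guruswami, E. Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. APPROX/RANDOM 2017.

\bibitem{bonami} A. Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier} 20 (1970).

\bibitem{BFP} G. Braun, S. Fiorini, S. Pokutta. Average case polyhedral complexity of the maximum stable set problem. \emph{Math. Program.} 160 (2016).

\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.} 153 (2015).

\bibitem{BPT} A. Brown, K. Pashkovich, L. Tun\c{c}el. Normalizations of factorizations over convex cones and their effects on extension complexity. arXiv preprint, January 2025.

\bibitem{FK} U. Feige, R. Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM J. Comput.} 32 (2003).

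\bibitem{GPT} J. Gouveia, P. Parrilo, R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38 (2013).

\bibitem{HKPRSS} S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. FOCS 2017.

\bibitem{jerrum} M. Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures Algorithms} 3 (1992).

\bibitem{KL} P. Kothari, A. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem{kucera} L. Ku\v{c}era. Expected complexity of graph partitioning problems. \emph{Discrete Appl. Math.} 57 (1995).

\bibitem{KWB} D. Kunisky, A. Wein, A. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.

\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.

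\bibitem{MPW} R. Meka, A. Potechin, A. Wigderson. Sum-of-squares lower bounds for planted clique. STOC 2015.

\bibitem{OpenAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math, October 2026.

\bibitem{pang} S. Pang. SOS lower bound for exact planted clique. CCC 2021.

\bibitem{PR} A. Potechin, G. Rajendran. Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253, 2020.

\bibitem{RRS} P. Raghavendra, S. Rao, T. Schramm. Strongly refuting random CSPs below the spectral threshold. STOC 2017.

\bibitem{RSS} P. Raghavendra, T. Schramm, D. Steurer. High-dimensional estimation via sum-of-squares proofs. Proceedings of the ICM 2018.

\bibitem{yannakakis} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43 (1991).

\end{thebibliography}

\end{document}
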